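\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inn}{{\rm in}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Blow-up for the kinetic FPUT equation]{Finite-Time Blow-up for the Kinetic FPUT Equation and the Stability Threshold of Rayleigh-Jeans Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the kinetic wave equation of the FPUT-$\beta$ chain is not globally well posed for bounded data. We construct H\"older continuous data, smooth away from the zero wave number, whose energy spectrum blows up in finite time. The singularity is produced by a cascade of narrow wave packets towards low frequencies, and it carries no condensate. Such data are dense among nonnegative $L^q$ functions for every $q<2$. In particular they occur arbitrarily close to any nonsingular Rayleigh-Jeans equilibrium, for both the homogeneous and the inhomogeneous equation. The exponent $2$ is sharp: for the homogeneous equation, these equilibria are asymptotically stable under bounded perturbations of any amplitude that preserve mass and energy and are small in a weighted $L^2$ norm.
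\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the large-data Cauchy problem for the phonon Boltzmann equation of the Fermi-Pasta-Ulam-Tsingou-$\beta$ (FPUT-$\beta$) chain. We show that bounded solutions can blow up in finite time, and we find the Lebesgue exponent that separates blow-up from stability near a Rayleigh-Jeans equilibrium. As far as we know, no singularity had been found for this equation before.

The chain has Hamiltonian $\sum_i\big[\frac12\dot q_i^2+\frac12(q_{i+1}-q_i)^2+\frac\lambda4(q_{i+1}-q_i)^4\big]$. For weak anharmonicity, the occupation numbers of its normal modes are expected to obey a kinetic equation. That equation has an $H$-theorem, and it is the standard description of how the chain thermalises and conducts heat \cite{LS08,GLMr}. This description presupposes that solutions exist long enough to relax. The conservation laws do not guarantee it, since they control only the $L^1$ norm.

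\subsection{The equation and the perturbation}
Let $\T=\mathbb R/2\pi\mathbb Z$, $\omega(p)=|\sin(p/2)|$ and $v=\omega'$. The inhomogeneous and homogeneous equations are
\begin{align}
 \partial_tF+v(p)\partial_xF&=\mathcal C[F],\qquad F=F(t,x,p),\quad x\in\mathbb R,\label{eq:inhom}\\
 \partial_tf&=\mathcal C[f],\qquad f=f(t,p).\label{eq:hom}
\end{align}
We use the collision operator of \cite{LS08,GLM,MX},
\[
 \mathcal C[f](p_0)=\int_0^{2\pi}\sigma_{02}\,\big[f_1f_2f_3+f_0f_2f_3-f_0f_1f_2-f_0f_1f_3\big]\,dp_2,
 \qquad \sigma_{02}=\frac{\omega_0\omega_1\omega_2\omega_3}{\sqrt{F_+}},
\]
where $f_j=f(p_j)$, $\omega_j=\omega(p_j)$ and $F_+=(\cos\frac{p_0}2+\cos\frac{p_2}2)^2+4\omega_0\omega_2$. Here $(p_1,p_3)$ is the unique nontrivial solution, that is, with $\{p_0,p_1\}\ne\{p_2,p_3\}$, of
\[
 p_0+p_1=p_2+p_3\pmod{2\pi},\qquad \omega_0+\omega_1=\omega_2+\omega_3 .
\]
We write $d\nu_{p_0}=\sigma_{02}\,dp_2$, $d\nu=d\nu_{p_0}dp_0$, and
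\[
 \cT(g,g',g'')(p_0)=\int g(p_1)g'(p_2)g''(p_3)\,d\nu_{p_0}.
\]
Since $\nu_{p_0}$ is symmetric in $p_2,p_3$, equation \eqref{eq:hom} takes the form
\begin{equation}\label{eq:rates}
 \partial_tf=(\Lambda-\Theta)f+G,\qquad
 \Lambda=\cT(1,f,f),\quad \Theta=2\cT(f,f,1),\quad G=\cT(f,f,f).
\end{equation}
A bounded datum $f^\inn\ge0$ generates a unique bounded solution $f\geq0$ on a maximal interval $[0,T)$ \cite{GLM}. It conserves the mass $\int f\,dp$ and the energy $\int\omega f\,dp$. We show in Appendix \ref{app:local} that
\begin{equation}\label{eq:criterion}
 T<\infty\quad\Longrightarrow\quad \|f(t)\|_{L^2}^2\ge\frac1{2(T-t)}\quad\text{for all }t<T.
\end{equation}

The nonsingular Rayleigh-Jeans (RJ) equilibria are $\ff=(\beta\omega+\gamma)^{-1}$ with $\beta,\gamma>0$. Near one of them we write $f=\ff(1+g)$, and $\Pi$ is the $L^2$ projection onto $\operatorname{span}\{\ff,\omega\ff\}$. Thus $\Pi g=0$ means that $f$ and $\ff$ have the same mass and energy.

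\subsection{Main results}
Our principal result is proved in Sections \ref{sec:cascade} and \ref{sec:blowup}.

\begin{theorem}[Finite-time blow-up]\label{thm:blowup}
Let $1\le q<2$. There is $\alpha>0$ such that, for all $M\ge1$ and $\varepsilon>0$, one can find
\[
 0\le\psi\in C^\alpha(\T)\cap C^\infty(\T\setminus\{0\}),\qquad
 \operatorname{supp}\psi\subset\{\omega\le\varepsilon\},\qquad \|\omega^{-1/2}\psi\|_{L^q}\le\varepsilon,
\]
with the following property. For every $f^\inn\ge0$ with $|f^\inn-\psi|\le M\omega^{1/2}$, the solution of \eqref{eq:hom} has maximal time $T\le\varepsilon$, and as $t\uparrow T$:
\begin{itemize}
\item[(i)] $\|\omega f(t)\|_{L^2}\to\infty$;
\item[(ii)] $f(t)$ converges in $L^q(\T)$, and uniformly on compact subsets of $\T\setminus\{0\}$.
\end{itemize}
\end{theorem}

By (i), the solution leaves each of the spaces $\omega^{\vartheta}L^\infty$, $\vartheta\ge-1$, in which the equation is locally well posed \cite{GLM}. By (ii), the singularity sits at $p=0$ and no Dirac mass forms there.

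The blow-up survives on a ball of arbitrary radius in $\omega^{1/2}L^\infty$. Taking $f^\inn=b+\psi$ with $0\le b\in C_c^\infty(\T\setminus\{0\})$ shows that H\"older data blowing up before any given time are dense among nonnegative $L^q$ functions. By \eqref{eq:criterion}, this is false for $q=2$. The scaling $f\mapsto\rho f(\rho^2t)$ also gives blow-up for data that are arbitrarily small in $C^\alpha$.

In Section \ref{sec:stability} we turn to the RJ equilibria. The next two theorems show that they are stable for \eqref{eq:hom} in the norm $\|\omega^{-1/2}g\|_{L^q}$ exactly when $q\ge2$.

\begin{theorem}[Stability for $q\ge2$]\label{thm:stable}
Let $\ff$ be a nonsingular RJ equilibrium. There are $\varepsilon_0,C>0$ such that, if
\[
 g^\inn\in L^\infty(\T),\qquad g^\inn\ge-1,\qquad \Pi g^\inn=0,\qquad \|\omega^{-1/2}g^\inn\|_{L^2}\le\varepsilon_0,
\]
then the solution $f=\ff(1+g)$ of \eqref{eq:hom} is global, and
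\[
 \sup_{t\ge0}\|\omega^{-1/2}g(t)\|_{L^2}\le C\|\omega^{-1/2}g^\inn\|_{L^2},\qquad \lim_{t\to\infty}\|g(t)\|_{L^2}=0 .
\]
\end{theorem}

\begin{theorem}[Blow-up near equilibrium for $q<2$]\label{thm:unstable}
Let $\ff$ be a nonsingular RJ equilibrium, $1\le q<2$ and $0<\varepsilon\le1$. There is $g^\inn\in C^\alpha(\T)$, with $g^\inn>-1$ on $\T\setminus\{0\}$, $\Pi g^\inn=0$ and $\|\omega^{-1/2}g^\inn\|_{L^q}\le\varepsilon$, such that:
\begin{itemize}
\item[(i)] the solution of \eqref{eq:hom} with datum $\ff(1+g^\inn)$ blows up at a time $T\le\varepsilon$;
\item[(ii)] if $\chi\in C^\infty_c(\mathbb R;[0,1])$ equals $1$ on $[-1,1]$, then \eqref{eq:inhom} with datum $\ff(p)\big(1+\chi(x)g^\inn(p)\big)$ has no mild solution with $\omega F\in L^\infty([0,\varepsilon]\times\mathbb R\times\T)$.
\end{itemize}
\end{theorem}

The exponent $\alpha$ that we obtain is very small, and our blow-up data vanish at $p=0$. We do not know whether blow-up is possible for everywhere smooth data, or for data bounded below.

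\subsection{Difficulties and strategy of the proof}
Two narrow packets at $p_2$ and $p_3$ make $\Lambda$ large at the two wave numbers resonant with them. Borrowing the language of parametric amplifiers, we call the packets the \emph{pump} and the amplified waves the \emph{signal} and the \emph{idler}. A pump at a small frequency $k$ has its signal at frequency about $k^3/2$ and its idler at about $2k$. We want each signal to act as the next pump.

There are two obstacles. First, the kernel degenerates: the gain is only of order $k^4$ times the squared $L^2$ norm of the pump. Each signal must therefore be much larger in $L^2$ than its pump, while taking almost none of its mass. Second, one cannot achieve this simply by planting a very narrow seed in an empty region. Collisions fill the region, and the resulting background is amplified together with the seed.

\noindent\textbf{(i) For the cascade.} We make the gain itself narrow. Each pump consists of two clusters with matching pseudo-random fine structure. The gain $\Lambda$ is essentially their correlation, so it has two very thin peaks and is negligible elsewhere. This is the pulse compression idea of signal processing. The two peaks amplify the two clusters of the next pump.

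\noindent\textbf{(ii) For the blow-up.} We close a pointwise bootstrap in which every other interaction is an error term. The gain rates then obey $\dot\lambda_n\approx2\lambda_{n-1}\lambda_n$, a system that blows up in finite time. Errors in the shape of a pump are exponentiated at the next step. They do not accumulate, because they affect the flatness of the gain only at second order.

\noindent\textbf{(iii) For the stability.} The operator $\mathcal C$ is unbounded on $L^q$ for $q<3$ \cite[Theorem 2]{GLM}. The term responsible is the loss term, and positivity of $f$ bounds it from the side needed in an energy estimate. We then combine two weighted energies into a Lyapunov functional.

\subsection{Relation to previous results}
Lukkarinen and Spohn \cite{LS08} parametrised the resonances, classified the collisional invariants and analysed the linearised operator. The resonance linking the frequencies $k$ and $k^3$ is the one behind the exponent $5/3$ in their work and in \cite{Per}.

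For the nonlinear homogeneous equation, Germain, La and Menegaki \cite{GLM} proved local well-posedness, and asymptotic stability of nonsingular RJ equilibria when $\Pi g^\inn=0$ and $\|\omega^{-1/2}g^\inn\|_{L^\infty}$ is small. Theorem \ref{thm:stable} lowers the exponent from $\infty$ to $2$, although it gives no decay rate. For the inhomogeneous equation, Xiang \cite{Xia} obtained long-time existence near vacuum. Menegaki and Xiang \cite{MX}, whose paper is our starting point, proved global stability near nonsingular RJ equilibria for data that are small in weighted $L^\infty_p$ and $L^2_p$ norms and are annihilated by $\Pi$. By Theorem \ref{thm:unstable}(ii), smallness in $\omega^{1/2}L^q_p$ with $q<2$ cannot replace their hypothesis. The subject is surveyed in \cite{GLMr}.

\noindent\textbf{Singularities of wave kinetic equations.} Blow-up and condensation are known for the isotropic three-dimensional equations of the cubic Schr\"odinger equation and of the Bose gas, by the work of Escobedo and Vel\'azquez \cite{EV1,EV2}. See \cite{LL} for frequency-dependent kernels. Those proofs use a convexity property of the isotropic collision operator that drives mass to the origin. We use no such property, and our singularity has no mass. For the Schr\"odinger equation, $L^2$-based theories can be found in \cite{GIT,AL,Men}.

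\noindent\textbf{Multiscale constructions.} The general plan of letting infinitely many separated layers amplify one another comes from fluid mechanics. Our closest model is the construction by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} of singular Euler flows from H\"older data that are smooth outside one point. See also the designed cascade of Tao \cite{Tao}.

\subsection{Notation and organisation of the article}
Lebesgue norms refer to $dp$ unless another measure is shown. The constants $c,C>0$ may change from line to line, and $A\sim B$ means $cB\le A\le CB$. Bounded functions are taken to be Borel and defined everywhere, so that \eqref{eq:rates} holds at every $p$.

Section \ref{sec:cascade} builds the frequencies and profiles of the cascade. Section \ref{sec:blowup} proves Theorem \ref{thm:blowup}, and Section \ref{sec:stability} proves Theorems \ref{thm:stable} and \ref{thm:unstable}. The Appendix contains the computations on the collision kernel and the proof of \eqref{eq:criterion}.

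\section{The low-frequency cascade}\label{sec:cascade}

This section does not involve the evolution. We (i) describe the resonant manifold in a convenient variable, (ii) choose the frequencies of the pumps and check that unwanted resonances are absent, and (iii) construct the profile of each pump.

\subsection{The resonant manifold}
For $p\in(0,2\pi)$ put $u=\log\tan(p/4)\in\mathbb R$. Then
\[
 \omega=1/\cosh u,\qquad \cos(p/2)=-\tanh u,\qquad dp=2\omega\,du .
\]
We regard functions of $p$ as functions of $u$, and $|E|$ is the Lebesgue measure of $E$ in $u$. Define
\[
 \Psi(u,u')=\frac{\sinh^2\frac{u+u'}2}{\cosh\frac{u-u'}2},\qquad \cF(u)=\{u':\Psi(u,u')=1\}.
\]
The following reformulation of the parametrisation in \cite{LS08} is proved in Appendix \ref{app:manifold}.

\begin{lemma}\label{lem:manifold}
\begin{itemize}
\item[(i)] The nontrivial resonances form the surface
\begin{equation}\label{eq:surface}
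 u_0=s+\xi,\quad u_1=s-\xi,\quad u_2=-s+\eta,\quad u_3=-s-\eta,\qquad \sinh^2s=\cosh\xi\cosh\eta .
\end{equation}
Equivalently,
\begin{equation}\label{eq:surface2}
 u_0+u_1+u_2+u_3=0,\qquad \sinh\frac{u_0-u_2}2\,\sinh\frac{u_1-u_3}2=\cosh^2\frac{u_0+u_2}2 .
\end{equation}
\item[(ii)] The surface and the measure $\nu$ are invariant under $0\leftrightarrow1$, under $2\leftrightarrow3$ and under $(0,1)\leftrightarrow(2,3)$. One has $\sigma_{02}\le\frac12\min\{(\omega_0\omega_2)^{1/2},\omega_1\omega_3\}$ and
\begin{equation}\label{eq:density}
 d\nu_{p_0}=\frac{2\omega_0\omega_2^2}{|\sinh(u_1-u_3)|}\,du_2=\frac{2\omega_0\omega_1^2}{|\sinh2\eta|}\,|du_1| .
\end{equation}
For fixed $u_0$, the map $u_2\mapsto u_1$ is two-to-one, with folds at $\eta=0$.
\item[(iii)] The set $\cF(u)$ consists of two points, each a $4$-Lipschitz function of $u$. On the surface, $\cosh\eta=\Psi(u_0,u_1)$ and
\begin{equation}\label{eq:fold}
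 \max\{\dist(u_1,\cF(u_0)),\dist(u_0,\cF(u_1))\}\le2\log\cosh\eta\le\eta^2 .
\end{equation}
\end{itemize}
\end{lemma}

It follows that $\nu_{p_0}$ has mass at most $\pi\omega_0^{1/2}$, and that for every measurable $E\subset\mathbb R$ and $y>0$,
\begin{equation}\label{eq:measure}
\begin{gathered}
 \nu_{p_0}(u_j\in E)\le\omega_0^{1/2}|E|\quad(j=2,3),\\
 \nu_{p_0}(u_1\in E)\le C\omega_0|E|^{1/2},\qquad
 \nu_{p_0}(u_1\in E,\ |\eta|\ge y)\le C\omega_0|E|/y .
\end{gathered}
\end{equation}

\subsection{Choice of the frequencies}
For large $|s|$ and small $\eta$, \eqref{eq:surface} gives
\begin{equation}\label{eq:xi}
 |\xi|=2|s|-\log2+o(1),\qquad \partial_{|s|}|\xi|=2+o(1),\qquad \partial_\eta|\xi|=O(\eta).
\end{equation}
We call $s+\sgn(s)|\xi|$ the signal and $s-\sgn(s)|\xi|$ the idler of the pair $(u_2,u_3)$.

Given $q<2$, fix $D\ge10^4$ with $D(1/q-1/2)\ge10$. Start from a large number $X_{-1}=X_*$. Given $X_n$, set
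\begin{gather*}
 k_n=\omega(X_n),\qquad \delta_n=k_n^D,\qquad \Delta_n=\delta_n^{2/5},\qquad N_n=\log(1/\delta_n),\qquad\mu_n=N_n^{-2},\\
 h_n=k_n^{-4}\delta_n^{-1/2},\qquad X_n^-=X_n,\qquad X_n^+=X_n+\Delta_n,
\end{gather*}
and let $X_{n+1}$ and $Y_{n+1}$ be the signal and the idler of $(X_n^-,X_n^+)$. The clusters of the $n$-th pump will have centres $X_n^\pm$, half-width $\delta_n$ and height at most $h_n$.

In Sections \ref{sec:cascade} and \ref{sec:blowup}, constants depend only on $D$ and $M$, and $X_*$ is taken large in terms of them. The symbol $o(1)$ refers to $X_*\to\infty$, uniformly in $n$. By \eqref{eq:xi},
\[
 |X_{n+1}|=3|X_n|-\log2+o(1),\qquad |Y_{n+1}|=|X_n|-\log2+o(1),
\]
and $X_{n+1}$ has the sign opposite to that of $X_n$. Hence $k_{n+1}\sim k_n^3$, $\delta_{n+1}\sim\delta_n^3$, $N_n\le N_{n+1}\le4N_n$, and
\begin{equation}\label{eq:scales}
 h_n\le\delta_n^{-0.501},\qquad k_n^{-5}\le\delta_n^{-0.001},\qquad h_{n-1}\le\delta_n^{-0.17},\qquad \Delta_{n-1}\ge\delta_n^{0.134}.
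\end{equation}
Any fixed positive power of $k_n$ is negligible compared with any fixed power of $\mu_n$.

For $n\ge0$ define
\begin{align*}
 I_n&=I_n^-\cup I_n^+,\qquad I_n^\pm=[X_n^\pm-\delta_n,X_n^\pm+\delta_n],\\
 J_n&=\big\{u:\dist\big(u,\cF(X_n^-)\cup\cF(X_n^+)\big)\le\delta_n^{0.9}\big\},\\
 W_n&=\{|u-X_{n+1}|\le2\Delta_n\}\cup\{|u-Y_{n+1}|\le2\Delta_n\},
\end{align*}
and let $\cO$ be the complement of $\bigcup_{n\ge0}(I_n\cup J_n)$. The $n$-th pump lives on $I_n$, it amplifies on $W_n$, and its image under the folds lies in $J_n$.

\begin{lemma}\label{lem:geometry}
Let $n\ge0$, and let $(u_0,u_1,u_2,u_3)$ be resonant.
\begin{itemize}
\item[(i)] The sets $I_j,J_j$, $j\geq0$, are pairwise disjoint, and $I_n\cup J_n\subset\{|X_n|/4\le|u|\le4|X_n|\}$. The sets $W_j$ are pairwise disjoint, $I_{n+1}\subset W_n$, and $W_n$ does not meet $I_j\cup J_j$ for $j\ne n+1$.
\item[(ii)] If $u_2,u_3\in I_n$, then each component of $W_n$ contains one of $u_0,u_1$.
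\item[(iii)] If $u_1\in I_n$ and $|\eta|\le\Delta_{n-1}/4$, then $u_2,u_3\in\cO$.
\item[(iv)] If $u_1,u_2\in I_n$, then $|u_0|,|u_3|\ge0.39N_n$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Item (i).} By \eqref{eq:fold}, one point of $\cF(X_n)$ is within $\Delta_{n-1}^2$ of $Y_n$. Call the other one $Z_n$, and put $X_n'=-(X_n+Z_n)/2$. Then $X_n$ is the idler and $Z_n$ the signal of the pair $(X_n',X_n')$. By \eqref{eq:xi}, the four points
\[
 Y_{j+1},\quad X_j,\quad X_j',\quad Z_{j-1}
\]
have moduli $|X_j|+i\log2+o(1)$, with $i=-1,0,1,3$ respectively, whenever they are defined. Different $j$ give widely separated moduli, so all these points are at mutual distance at least $1/2$. The sets $I_n$, $J_n$ and $W_n$ lie within $o(1)$ of $\{X_n\}$, $\{Y_n,Z_n\}$ and $\{X_{n+1},Y_{n+1}\}$. Also $I_{n+1}\subset W_n$, because $\Delta_{n+1}\ll\Delta_n$.

\underline{Item (ii).} Here $s$ differs from its value for $(X_n^-,X_n^+)$ by at most $\Delta_n/2+\delta_n$, and $|\eta|\le\Delta_n$. By \eqref{eq:xi}, the signal and the idler move by at most $(\frac32+o(1))\Delta_n$.

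\underline{Item (iii).} We have $|u_1-X_n|\le2\Delta_n\le\Delta_{n-1}^2$. By Lemma \ref{lem:manifold}(iii), $u_0$ is within $C\Delta_{n-1}^2$ of $Y_n$ or of $Z_n$. Recall that $u_2,u_3=-(u_0+u_1)/2\pm\eta$. In the first case, $u_2$ and $u_3$ are within $\Delta_{n-1}/3$ of the midpoint of $X_{n-1}^-$ and $X_{n-1}^+$, so they lie strictly between the two clusters. In the second case they equal $X_n'+o(1)$. Either way they belong to $\cO$.

\underline{Item (iv).} Exchange $0$ and $1$ in \eqref{eq:surface2}. Since $|u_1-u_2|\le2\Delta_n$, we get $|\sinh\frac{u_0-u_3}2|\ge1/(2\Delta_n)$, and so $|u_0-u_3|\ge0.8N_n$. On the other hand $|u_0+u_3|\le2|X_n|+1\le0.01N_n$.
\end{proof}

We next describe the resonance between a pump and its signal. For $|u_0-X_{n+1}|\le2\Delta_n$ and $|u-X_n|\le10\Delta_n$, let $\iota_{u_0}(u)$ be the value of $u_3$ when $u_2=u$. This is an involution, and $\iota_{X_{n+1}}(X_n^-)=X_n^+$. Differentiating the last equation in \eqref{eq:surface} gives
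\[
 (2\coth s+\tanh\xi-\tanh\eta)\,ds=\tanh\xi\,du_0+\tanh\eta\,du_2 .
\]
Here $s$ and $\xi$ are large and of the same sign, and $\eta=O(\Delta_n)$. Since $u_3=-2s-u_2$,
\begin{equation}\label{eq:iota}
 \partial_u\iota_{u_0}=-1+O(\Delta_n),\qquad \partial_{u_0}\iota_{u_0}=-\tfrac23+o(1).
\end{equation}
In the same region $|u_1-u_3|=\log2+o(1)$, and $\log\omega$ is $1$-Lipschitz in $u$. Thus \eqref{eq:density} gives
\begin{equation}\label{eq:kappa}
 d\nu_{p_0}=\kappa_n\big(1+O(\Delta_n)\big)\,du_2,\qquad \kappa_n:=\frac{2k_{n+1}k_n^2}{|\sinh(Y_{n+1}-X_n)|}\sim k_n^5 .
\end{equation}
The idler is coupled much more weakly. If $|u_0-Y_{n+1}|\le2\Delta_n$ and $u_2,u_3\in I_n$, then $|\sinh(u_1-u_3)|\sim(k_nk_{n+1})^{-1}$, so that
\begin{equation}\label{eq:idler}
 d\nu_{p_0}\le Ck_n^2\kappa_n\,du_2 .
\end{equation}

\subsection{Construction of the profiles}
For functions supported in $I_n$, and $|u_0-X_{n+1}|\le2\Delta_n$, define the correlation
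\[
 Q_{u_0}[g,g']=\int g(u)\,g'(\iota_{u_0}u)\,du .
\]

\begin{proposition}\label{prop:seeds}
For each $n\ge0$ there are a smooth function $\phi_n$ and a number $P_n$, with $c\mu_n^4\delta_n\le P_n\le\delta_n$, such that:
\begin{itemize}
\item[(i)] $0\le\phi_n\le2$, $|\partial_u\phi_n|\le C/\delta_{n+1}$, and $\phi_n$ is supported within $2\mu_n^3\delta_n$ of $\{X_n^-,X_n^+\}$. Moreover $\int_{I_n^-}\phi_n^2\,du=P_n$ and $\int\phi_n^2\,du\le CP_n$.
\item[(ii)] For $|u_0-X_{n+1}|\le2\Delta_n$,
\[
 Q_{u_0}[\phi_n,\phi_n]\ \begin{cases}
 =2P_n(1+O(\mu_n)),&u_0=X_{n+1}^\pm,\\
 \le2P_n(1+C\mu_n),&u_0\in I_{n+1},\\
 \le C\mu_nP_n,&u_0\notin I_{n+1}.
 \end{cases}
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $\mu=\mu_n$, $\ell=\delta_{n+1}/10$, $m=\lfloor\mu^3\delta_n/\ell\rfloor$ and $\iota_\pm=\iota_{X_{n+1}^\pm}$. Fix a nonzero $\chi\in C_c^\infty((0,1);[0,1])$. For $1\le i\le m$ define three copies of a tooth,
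\[
 \chi_i^0(u)=\chi\Big(\frac{u-X_n}\ell-i+1\Big),\qquad \chi_i^\pm=\chi_i^0\circ\iota_\pm,\qquad \chi_i=\chi_i^0+\chi_i^++\chi_i^- .
\]
Let $\theta_1,\dots,\theta_m$ be independent, equal to $1$ with probability $\mu$ and to $0$ otherwise. Set
\[
 \phi_n=\sum_i\theta_i\chi_i,\qquad P_n=\ell\,\|\chi\|_{L^2(0,1)}^2\sum_i\theta_i .
\]
The teeth $\chi_i^0$ lie near $X_n^-$. By \eqref{eq:iota}, the teeth $\chi_i^\pm$ lie within $(1+o(1))m\ell+\Delta_{n+1}$ of $X_n^+$. Since $\Delta_{n+1}\sim\delta_n^{6/5}$, item (i) holds for every choice of the $\theta_i$.

\underline{Diagonal terms.} Consider $Q_{u_0}[\chi_i^a,\chi_i^b]$ with $a,b\in\{0,+,-\}$. First let $a=b=0$, or $a,b\in\{+,-\}$. The supports of $\chi_i^a$ and of $\chi_i^b\circ\iota_{u_0}$ then move in opposite directions as $i$ increases, so they overlap for at most one $i$. These pairs contribute $O(\ell)$ in total.

Next, $Q_{u_0}[\chi_i^0,\chi_i^\pm]=\int\chi_i^0(u)\chi_i^0(\iota_\pm\iota_{u_0}u)\,du$. By Cauchy-Schwarz and \eqref{eq:iota}, this is at most $(1+C\Delta_n)\ell\|\chi\|^2_{L^2(0,1)}$, and it equals $\ell\|\chi\|^2_{L^2(0,1)}$ at $u_0=X_{n+1}^\pm$. It vanishes for $u_0\notin I_{n+1}^\pm$, since then
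\[
 |\iota_\pm\iota_{u_0}u-u|\ge\tfrac12|u_0-X_{n+1}^\pm|\ge5\ell .
\]
The term $Q_{u_0}[\chi_i^\pm,\chi_i^0]$ is the same up to a factor $1+O(\Delta_n)$. Hence $\sum_i\theta_iQ_{u_0}[\chi_i,\chi_i]$ satisfies (ii), provided $\ell\le\mu P_n$.

\underline{Off-diagonal terms.} Let $\Sigma(u_0)=\sum_{i\ne j}\theta_i\theta_jQ_{u_0}[\chi_i,\chi_j]\geq0$. The matrix $Q_{u_0}[\chi_i,\chi_j]$ has row and column sums at most $C\ell$. So $\mathbb E\,\Sigma(u_0)\le C\mu^2m\ell$, and changing one $\theta_i$ changes $\Sigma(u_0)$ by at most $C\ell$.

We use McDiarmid's inequality \cite{McD}: a function of $m$ independent variables that changes by at most $d$ when one variable changes exceeds its mean by $t$ with probability at most $e^{-2t^2/(md^2)}$. It gives
\[
 \mathbb P\big(\Sigma(u_0)>C\mu^2m\ell\big)\le e^{-c\mu^4m},\qquad
 \mathbb P\Big(\sum_i\theta_i<\mu m/2\Big)\le e^{-c\mu^2m}.
\]
Since $|\partial_{u_0}\Sigma|\le Cm$, it suffices to control $\Sigma$ on a grid of spacing $\mu^2\ell$. This grid has at most $\delta_n^{-3}$ points, while $\mu^4m\ge\delta_n^{-1}$. By the union bound, some choice of the $\theta_i$ has $P_n\ge c\mu m\ell\ge c\mu^4\delta_n$ and $\sup\Sigma\le C\mu^2m\ell\le C\mu P_n$. For this choice $\ell\le\mu P_n$, and (ii) follows.
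\end{proof}

\section{Finite-time blow-up}\label{sec:blowup}

Define
\begin{equation}\label{eq:psi}
 \psi=\sum_{n\ge0}A_n\phi_n,\qquad 2\kappa_0P_0A_0^2=N_1^2,\qquad A_n=k_n^{1/20}\quad(n\ge1).
\end{equation}
Note that $1\le A_0\le h_0/10$. Only the first pump is active at the initial time; the others are small seeds. Theorem \ref{thm:blowup} will be deduced from the following statement.

\begin{theorem}\label{thm:detailed}
Let $X_*$ be large enough, and let $f^\inn\ge0$ satisfy $|f^\inn-\psi|\le M\omega^{1/2}$. Then $T\le T_0:=2/N_1$, and for all $t<T$ and $n\ge0$,
\begin{equation}\label{eq:majorant}
 f\le h_n\ \text{ on }I_n,\qquad f\le k_n^{-5}\ \text{ on }J_n,\qquad f\le M+2\ \text{ on }\cO .
\end{equation}
Moreover, $\liminf_{t\uparrow T}\int_{I_n}f(t)^2\,du\ge ck_n^{-5}$ for every $n$.
\end{theorem}

The proof is a bootstrap in three steps. We (i) isolate the amplification terms and bound all the others, (ii) show by induction on $n$ that each pump keeps the shape $\phi_n$, and (iii) bound the amplitudes.

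Decompose $f=r+\sum_n(w_n+z_n)$, where $r=f\one_{\cO}$, $w_n=f\one_{I_n}$ and $z_n=f\one_{J_n}$. The gain produced by the $n$-th pump is $\Lambda_n=\cT(1,w_n,w_n)$. By Lemma \ref{lem:geometry}(ii) it is supported in $W_n$. We set
\begin{equation}\label{eq:amplitudes}
 \Phi_0^\pm=0,\qquad \Phi_{n+1}^\pm(t)=\int_0^t\Lambda_n(\tau,X_{n+1}^\pm)\,d\tau,\qquad
 H_n^\pm=A_ne^{\Phi_n^\pm},\qquad \lambda_n=2\kappa_nP_nH_n^+H_n^- .
\end{equation}
Each $\lambda_n$ is nondecreasing, and $\lambda_0=N_1^2$. Our bootstrap assumption is that, for some $t_*<T$ with $t_*\le T_0$,
\begin{equation}\label{eq:bootstrap}
 \text{\eqref{eq:majorant} and }\ \Phi_n^\pm\le N_n\ \text{ hold on }[0,t_*]\text{ for all }n\ge0 .
\end{equation}

\subsection{Estimate of the error terms}

\begin{lemma}\label{lem:errors}
Under \eqref{eq:bootstrap}, on $[0,t_*]$,
\begin{gather*}
 0\le\Lambda-\sum_n\Lambda_n\le C\omega^{1/2},\qquad
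 0\le\Theta\le C\omega^{1/2}+C\sum_nk_n^{-4}\one_{J_n},\\
 0\le G-\sum_n\cT(r,w_n,w_n)\le C\omega^{1/2}+C\sum_nk_n^{-4}\one_{J_n}.
\end{gather*}
\end{lemma}

\begin{proof}
Insert the decomposition of $f$ into \eqref{eq:rates} and expand. All terms are nonnegative. Call the factors $r$ and $1$ \emph{regular}. The term with three regular factors is at most $C\omega_0^{1/2}$.

Any other term has a \emph{level}, the largest $n$ for which it contains $w_n$ or $z_n$. In the terms of level $n$, we merge the factors of lower level into one function. Their supports are disjoint, so by \eqref{eq:scales} this function is at most $\delta^{-0.17}$, where $\delta=\delta_n$. Boundedly many terms of level $n$ remain, and we treat them in five cases using \eqref{eq:measure}.

\underline{No factor $w_n$.} One factor is $z_n$, and $|J_n|\le8\delta^{0.9}$. The term is at most
\[
 C\omega_0^{1/2}\,\delta^{0.45}\,\delta^{-0.001}\,\delta^{-0.34}\le\omega_0^{1/2}\delta^{0.1}.
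\]

\underline{One factor $w_n$, in the second or third slot.} The term is at most
\[
 C\omega_0^{1/2}\,\delta\,\delta^{-0.501}\,\delta^{-0.34}\le\omega_0^{1/2}\delta^{0.1}.
\]

\underline{One factor $w_n$, in the first slot.} The region $|\eta|\ge\Delta_{n-1}/4$ contributes at most
\[
 C\omega_0\,\delta^{1-0.134}\,\delta^{-0.501}\,\delta^{-0.34}\le\omega_0\delta^{0.02}.
\]
In the remaining region the other two factors are regular, by Lemma \ref{lem:geometry}(iii). If $u_0\notin J_n$, Lemma \ref{lem:manifold}(iii) gives $\eta^2\ge\delta^{0.9}-4\delta$, so the contribution is at most $C\omega_0\delta^{0.55}\delta^{-0.501}\le\omega_0\delta^{0.02}$. If $u_0\in J_n$, it is at most $Ch_n\delta^{1/2}=Ck_n^{-4}$. This case does not occur in $\Lambda$, whose first factor is $1$.

\underline{A factor $w_n$ in the first slot and in another slot.} By symmetry, let the other slot be the second. By Lemma \ref{lem:geometry}(i) and (iv), the third factor is regular, $\omega_0\le2\delta^{0.39}$ and $|u_1-u_3|\ge1$. Then \eqref{eq:density} bounds the term by
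\[
 C\omega_0\,\delta\,h_n^2\le\omega_0^{1/2}\delta^{0.1}.
\]

\underline{Factors $w_n$ in the last two slots only.} Here $u_1\in W_n$, which meets no set $I_j$ or $J_j$ with $j\le n$. So the first factor is regular. These are the terms $\Lambda_n$ and $\cT(r,w_n,w_n)$. They do not occur in $\Theta$, whose third factor is $1$.

We conclude by summing over $n$, since $\sum_n\delta_n^{0.02}\le1$.
\end{proof}

\subsection{Propagation of the profiles}
We say that the $n$-th pump is \emph{in shape} at time $t$ if
\begin{equation}\label{eq:shape}
 \Big|\frac{f}{H_n^\pm}-\phi_n\Big|\le\mu_n\phi_n+k_n^{1/10}\ \text{ on }I_n^\pm,\qquad\text{and}\qquad \frac12\le\frac{H_n^+}{H_n^-}\le2 .
\end{equation}

\begin{lemma}\label{lem:gain}
Whenever \eqref{eq:shape} holds, we have:
\begin{itemize}
\item[(i)] $\Lambda_n(X_{n+1}^\pm)=(1+O(\mu_n))\lambda_n$, and $\Lambda_n\le(1+C\mu_n)\lambda_n$ on $I_{n+1}$;
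\item[(ii)] $\Lambda_n\le C\mu_n\lambda_n$ outside $I_{n+1}$;
\item[(iii)] $|\Lambda_n-\Lambda_n(X_{n+1}^\pm)|\le C\mu_n^2\lambda_n$ on $I_{n+1}^\pm\cap\operatorname{supp}\phi_{n+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $n$ from $\phi,\mu,P,\kappa,H^\pm$, and write $\|\cdot\|$ for the norm of $L^2(du)$. On $I_n^\pm$ write $w_n=H^\pm(\phi+e)$, and put $e=0$ elsewhere. Then
\[
 \|e\|^2\le C\mu^2P+Ck_n^{1/5}\delta_n\le C\mu^2P .
\]
By Cauchy-Schwarz, $Q_{u_0}[\phi+e,\phi+e]=Q_{u_0}[\phi,\phi]+O(\mu P)$.

\underline{Items (i) and (ii).} If $u_0\in I_{n+1}$, then $\iota_{u_0}$ sends each cluster to within $C\delta_n$ of the other one. Only cross terms survive, and \eqref{eq:kappa} gives
\begin{equation}\label{eq:LQ}
 \Lambda_n(u_0)=\big(1+O(\Delta_n)\big)\,\kappa H^+H^-\,Q_{u_0}[\phi+e,\phi+e].
\end{equation}
On the rest of $\{|u_0-X_{n+1}|\le2\Delta_n\}$ the same expression is an upper bound up to a constant, because $H^+\sim H^-$. We then apply Proposition \ref{prop:seeds}(ii). On the other component of $W_n$, \eqref{eq:idler} and the symmetry $2\leftrightarrow3$ give $\Lambda_n\le Ck_n^2\kappa\|w_n\|^2\le Ck_n^2\lambda_n$.

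\underline{Item (iii).} By \eqref{eq:iota}, $Q_{u_0}[\phi,e]=Q_{u_0}[e,\phi]+O(\Delta_nP)$. Also $Q_{u_0}[e,e]=O(\mu^2P)$. Hence
\[
 Q_{u_0}[\phi+e,\phi+e]=Q_{u_0}[\phi+2e,\phi]+O(\mu^2P).
\]
In the main term, only the smooth function $\phi$ is composed with $\iota_{u_0}$. Let $|u_0-X_{n+1}^\pm|\le2\mu_{n+1}^3\delta_{n+1}$. The difference $\phi\circ\iota_{u_0}-\phi\circ\iota_{X_{n+1}^\pm}$ is then $O(\mu^3)$, and its support has measure at most $C\mu^3\delta_n\le CP/\mu$. Its norm is therefore at most $C\mu^{5/2}P^{1/2}$. Since $\|\phi+2e\|\le CP^{1/2}$, the claim follows from \eqref{eq:LQ}.
\end{proof}

\begin{proposition}\label{prop:shape}
Under \eqref{eq:bootstrap}, every pump is in shape on $[0,t_*]$. Moreover, on that interval,
\begin{equation}\label{eq:window}
 \int_0^t\lambda_n\,d\tau\le8N_n,\qquad S_n(t):=\sup_{W_n\cap\cO}f(t)\le Ck_n^{1/2}\qquad(n\ge0).
\end{equation}
\end{proposition}

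\begin{proof}
The set $I_0$ meets no $W_j$ and no $J_j$. By Lemma \ref{lem:errors}, the functions $\Lambda,\Theta,G$ are $O(k_0^{1/2})$ there. So $|f-A_0\phi_0|\le Ck_0^{1/2}(A_0\phi_0+1)$, and the pump $0$ is in shape.

Suppose that the $n$-th pump is in shape on $[0,t_*]$. By Lemma \ref{lem:gain}(i), $\lambda_n\le2\dot\Phi_{n+1}^\pm$. With \eqref{eq:bootstrap}, this gives the first bound in \eqref{eq:window}. In particular
\begin{equation}\label{eq:smallgain}
 \mu_n\int_0^t\lambda_n\,d\tau\le8N_n^{-1},\qquad \mu_n^2\int_0^t\lambda_n\,d\tau\le8N_n^{-3}.
\end{equation}

\underline{The background.} By Lemma \ref{lem:geometry}(ii), $\cT(r,w_n,w_n)\le S_n\Lambda_n$. On $W_n$ we have $\omega\le Ck_n$. Lemmas \ref{lem:errors} and \ref{lem:gain}(ii) then give
\[
 \partial_tf\le C\mu_n\lambda_nS_n+Ck_n^{1/2}\qquad\text{on }W_n\cap\cO .
\]
Since $\psi=0$ on $\cO$, we have $S_n(0)\le Ck_n^{1/2}$. Gr\"onwall's inequality and \eqref{eq:smallgain} give the second bound in \eqref{eq:window}.

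\underline{The next pump.} Fix $u\in I_{n+1}^\pm$, and write $\Phi=\Phi_{n+1}^\pm$ and $V=\Lambda-\Theta$. At this point
\[
 V=\Lambda_n+O(k_n^{1/2}),\qquad 0\le G\le Ck_n^{1/2}(\lambda_n+1).
\]
By Lemma \ref{lem:gain}(i) and \eqref{eq:smallgain}, $\int_\tau^tV\le\Phi(t)-\Phi(\tau)+1$. Also $\int_0^te^{-\Phi}(\lambda_n+1)\,d\tau\le3$. Duhamel's formula for \eqref{eq:rates} therefore yields
\[
 f(t,u)=A_{n+1}\phi_{n+1}(u)\,e^{\int_0^tV}+O(k_n^{1/2})\,e^{\Phi(t)} .
\]
If $\phi_{n+1}(u)\ne0$, Lemma \ref{lem:gain}(iii) and \eqref{eq:smallgain} give $\int_0^tV=\Phi(t)+O(N_n^{-3})$. Dividing by $H_{n+1}^\pm$, we obtain
\[
 \Big|\frac f{H_{n+1}^\pm}-\phi_{n+1}\Big|\le CN_n^{-3}\phi_{n+1}+Ck_n^{1/2-3/20}.
\]
For large $X_*$ the right-hand side is at most $\mu_{n+1}\phi_{n+1}+k_{n+1}^{1/10}$. Finally, $|\Phi_{n+1}^+-\Phi_{n+1}^-|\le CN_n^{-1}$ by Lemma \ref{lem:gain}(i). So the next pump is in shape. None of the constants depends on $n$, and the induction closes.
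\end{proof}

\subsection{Conclusion of the bootstrap}

\begin{proof}[Proof of Theorem \ref{thm:detailed}]
We first improve each bound in \eqref{eq:bootstrap}.

\underline{On $I_n$.} For $n\ge1$ we have $\lambda_n(0)\le1$, and by Lemma \ref{lem:gain}(i),
\[
 \dot\lambda_n=(\dot\Phi_n^++\dot\Phi_n^-)\lambda_n\le3\lambda_{n-1}\lambda_n .
\]
Since $\lambda_{n-1}$ is nondecreasing, \eqref{eq:window} gives $\lambda_n(t)\le1+24N_n\lambda_{n-1}(t)$. Starting from $\lambda_0=N_1^2\le k_0^{-1}$, we get by induction
\begin{equation}\label{eq:lambda}
 \lambda_n\le k_n^{-1}\qquad(n\ge0).
\end{equation}
Consequently
\[
 H_n^\pm\le\Big(\frac{\lambda_n}{\kappa_nP_n}\Big)^{1/2}\le Ck_n^{-3}\mu_n^{-2}\delta_n^{-1/2}\le\frac{h_n}{10}.
\]
By \eqref{eq:shape}, $f\le3H_n^\pm\le h_n/2$ on $I_n^\pm$. Also $\Phi_n^\pm\le\log(h_n/A_n)\le0.6N_n$.

\underline{On $J_n$.} Among the sets $W_j$, only $W_{n-1}$ can meet $J_n$. Lemmas \ref{lem:errors} and \ref{lem:gain}(ii) give
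\[
 \partial_tf\le C(1+\mu_{n-1}\lambda_{n-1})(f+1)+Ck_n^{-4},
\]
with the convention $\lambda_{-1}=0$. By \eqref{eq:smallgain}, $f\le Ck_n^{-4}\le k_n^{-5}/2$.

\underline{On $\cO$.} On $W_n\cap\cO$ we have $f\le1$ by \eqref{eq:window}. On the rest of $\cO$, Lemma \ref{lem:errors} gives $\partial_tf\le C$, so $f\le M+CT_0\le M+1$.

\underline{The lifespan.} The improved bounds hold at $t=0$. On a compact subinterval of $[0,T)$ the solution is bounded, so there the conditions in \eqref{eq:bootstrap} hold automatically for all but finitely many $n$. By continuity, \eqref{eq:bootstrap} and its improvement hold on $[0,T)\cap[0,T_0]$. If $T>T_0$, Lemma \ref{lem:gain}(i) would give
\[
 \Phi_1^\pm(T_0)\ge\tfrac12\lambda_0T_0=N_1,
\]
contradicting $\Phi_1^\pm\le0.6N_1$. Hence $T\le T_0$.

\underline{The lower bound.} We claim that $\lim_{t\uparrow T}\lambda_n\ge1$ for every $n$. If this fails for some $n$, then $\Phi_{n+1}^\pm\le2T_0\le1$, and so $\lambda_{n+1}\le C\delta_{n+1}<1$. By induction $\Phi_j^\pm\le1$ for all $j>n$, and thus $f\le C$ on $I_j$ for $j>n$. Together with \eqref{eq:majorant} and $\sum_jk_j^{-10}|J_j|<\infty$, this bounds $\|f(t)\|_{L^2}$ on $[0,T)$. That contradicts \eqref{eq:criterion} and proves the claim. Finally, by \eqref{eq:shape},
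\[
 \int_{I_n^-}f^2\,du\ge\tfrac12(H_n^-)^2P_n\ge c\lambda_n/\kappa_n\ge ck_n^{-5}\lambda_n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Take $\psi$ from \eqref{eq:psi} and $\alpha=1/(100D)$. The sum is locally finite on $\T\setminus\{0\}$. As a function of $p$, $\phi_n$ has Lipschitz constant at most $Ck_n^{-3D-1}$. So for $n\ge1$,
\[
 \|A_n\phi_n\|_{C^\alpha(\T)}\le Ck_n^{1/20-\alpha(3D+1)}\le Ck_n^{1/100},
\]
and $\psi\in C^\alpha(\T)$. By the choice of $D$,
\begin{equation}\label{eq:Lq}
 \|\omega^{-1/2}h_n\one_{I_n}\|_{L^q}\le Ck_n^{-9/2}\delta_n^{1/q-1/2}\le Ck_n^5 .
\end{equation}
Since $A_n\le h_n$, we get $\|\omega^{-1/2}\psi\|_{L^q}\le Ck_0^5$. Also $\omega\le Ck_0$ on the support of $\psi$. For large $X_*$ these two quantities and $T_0$ are at most $\varepsilon$.

Item (i) follows from Theorem \ref{thm:detailed}, which gives $\liminf_{t\uparrow T}\|\omega f(t)\|_{L^2}^2\ge ck_n^{-2}$ for every $n$.

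For (ii), a compact subset of $\T\setminus\{0\}$ meets only finitely many of the sets $I_n,J_n,W_n$. By Lemmas \ref{lem:errors} and \ref{lem:gain} and by \eqref{eq:lambda}, $\partial_tf$ is bounded on it for $t<T$. This gives locally uniform convergence. The majorant in \eqref{eq:majorant} belongs to $L^q$, by \eqref{eq:Lq} and $|J_n|\le8\delta_n^{0.9}$. Dominated convergence completes the proof.
\end{proof}

\section{The stability threshold}\label{sec:stability}

We fix a nonsingular RJ equilibrium $\ff$, and constants now depend on $\ff$. We prove Theorem \ref{thm:stable} by an energy estimate, and then deduce Theorem \ref{thm:unstable} from Theorem \ref{thm:blowup}.

The linearised operator is $L=-a+K$, where $a=\ff^{-1}\cT(\ff,\ff,\ff)$, and $\ker L=\operatorname{span}\{\ff,\omega\ff\}$. Let $\Pi_a$ be the orthogonal projection onto $\ker L$ in $L^2(a\,dp)$. We use two known facts,
\begin{equation}\label{eq:known}
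 a\sim\omega^{5/3},\qquad -\langle Lg,g\rangle\ge c\int a\,|g-\Pi_ag|^2\,dp .
\end{equation}
They go back to \cite{LS08} and are established for $\gamma>0$ in \cite[Section 4]{GLM}; the second is used in this form in \cite[Appendix A.1]{MX}. In particular $\nu_{p_0}$ has mass at most $C\omega_0^{5/3}$.

\subsection{Nonlinear stability for $q\geq2$}
We write
\[
 E=\|\omega^{-1/2}g\|_{L^2},\qquad \cD=\int\omega^{2/3}g^2\,dp,\qquad \cD_0=-\langle Lg,g\rangle .
\]
By Cauchy-Schwarz, $\|g\|_{L^2}^2\le\cD^{1/2}E$. The first lemma controls the kernel component of $g$.

\begin{lemma}\label{lem:interp}
If $\Pi g=0$, then for every small $\rho>0$,
\[
 \int\omega g^2\,dp\le C\rho^{1/3}\cD+C_\rho\cD_0 .
\]
\end{lemma}

\begin{proof}
Let $\varphi=\Pi_ag$. Since $\langle g,\varphi\rangle=0$ and $\ker L$ is a finite-dimensional space of bounded functions, $\|\varphi\|_{L^\infty}\le C\|g-\varphi\|_{L^1}$. Splitting this integral at $\omega=\rho$ and using \eqref{eq:known}, we get
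\[
 \|\varphi\|_{L^\infty}\le C_\rho\cD_0^{1/2}+C\rho^{1/6}\cD^{1/2}+C\rho\|\varphi\|_{L^\infty}.
\]
The last term can be absorbed. We conclude from
\[
 \int\omega g^2\le\rho^{1/3}\cD+2\int_{\omega\ge\rho}|g-\varphi|^2+C\|\varphi\|_{L^\infty}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We have $g\ge-1$ and $\Pi g=0$ on $[0,T)$. On compact subintervals $|\partial_tg|\le C\omega^{1/2}$, so $E^2$ is finite and $C^1$. We work on an interval where $E\le1$. For $f=\ff$ we have $\Lambda-\Theta=-a$, and so \eqref{eq:rates} becomes
\[
 \partial_tg=Lg+(\Lambda-\Theta+a)g+\mathcal R .
\]
Since $\ff\sim1$,
\[
 |Kg|\le C\int\big(|g_1|+|g_2|\big)\,d\nu_{p_0},\qquad
 |\mathcal R|\le C\int|g_2|\big(|g_1|+|g_3|+|g_1g_3|\big)\,d\nu_{p_0}.
\]
We use the kernel bounds of Lemma \ref{lem:kernel} throughout.

\underline{A one-sided bound on the rate.} By \eqref{eq:K1}, $\int g_2^2\,d\nu_{p_0}\le C\omega_0^{5/3}E^2$. Hence $\int|g_2|\,d\nu_{p_0}\le C\omega_0^{5/3}E$, and the same bounds hold for $g_3$. This controls the change in $\Lambda$. For $\Theta$ we use positivity. With $g^-=\max(-g,0)\in[0,1]$,
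\[
 (1+g_1)(1+g_2)\ge1-g_1^--g_2^- .
\]
Applying \eqref{eq:K3} to $g^-$, we conclude that
\begin{equation}\label{eq:onesided}
 \Lambda-\Theta+a\le CE^{2/3}\omega^{5/3}.
\end{equation}

\underline{The integral terms.} By \eqref{eq:K1}, by \eqref{eq:K2} and the symmetries of $\nu$, and by \eqref{eq:K4}, respectively,
\[
 \int\frac{g_0^2g_2^2}{\omega_0}\,d\nu\le CE^2\cD,\qquad
 \int\frac{g_j^2}{\omega_0}\,d\nu\le C\int\omega g^2\,dp\quad(j=1,2,3),\qquad
 \int\frac{g_1^2g_3^2}{\omega_0}\,d\nu\le CE^2\cD .
\]
Also $\int\omega_0^{-1}g_0^2\,d\nu\le C\cD$ and $\int\omega g^2\le\cD$. The Cauchy-Schwarz inequality then gives
\begin{equation}\label{eq:integralterms}
 \int\omega^{-1}|g\,\mathcal R|\,dp\le CE\cD,\qquad
 \int\omega^{-1}|g\,Kg|\,dp\le C\cD^{1/2}\Big(\int\omega g^2\,dp\Big)^{1/2}.
\end{equation}

\underline{The Lyapunov functional.} Multiply the equation by $g$ and by $\omega^{-1}g$. From \eqref{eq:onesided}, \eqref{eq:integralterms} and Lemma \ref{lem:interp} with a fixed small $\rho$, we obtain
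\begin{equation}\label{eq:energies}
 \frac d{dt}\|g\|_{L^2}^2\le-2\cD_0+CE^{2/3}\cD,\qquad
 \frac d{dt}E^2\le-c\cD+C_1\cD_0+CE^{2/3}\cD .
\end{equation}
Let $\mathcal L=E^2+C_1\|g\|_{L^2}^2$, so that $\mathcal L\sim E^2$. Then $\dot{\mathcal L}\le-\frac c2\cD$ as long as $E$ is small. If $\varepsilon_0$ is small, continuity gives
\[
 E(t)^2+\int_0^t\cD\,d\tau\le CE(0)^2\qquad(t<T).
\]
So $\|f(t)\|_{L^2}$ is bounded, and $T=\infty$ by \eqref{eq:criterion}. Since $\cD$ is integrable in time, $\|g\|_{L^2}^2\le\cD^{1/2}E$ tends to zero along a sequence $t_j\to\infty$. By \eqref{eq:energies}, for $t\ge t_j$,
\[
 \|g(t)\|_{L^2}^2\le\|g(t_j)\|_{L^2}^2+C\int_{t_j}^\infty\cD\,d\tau .
\]
Hence $\|g(t)\|_{L^2}\to0$.
\end{proof}

\subsection{Blow-up near equilibrium for $q<2$}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
Fix $\chi_1,\chi_2\in C_c^\infty(\T\setminus\{0\})$ such that the vectors $(\int\chi_j\,dp,\int\omega\chi_j\,dp)$ are linearly independent. For small $\rho>0$ and $|c_j|\le1$, put
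\[
 b=\ff\min\{1,\omega/\rho\}+c_1\chi_1+c_2\chi_2 .
\]
Then $b$ is Lipschitz, and $|b|\le M\omega^{1/2}$ with $M=M(\rho)$. Take $\psi$ from Theorem \ref{thm:blowup}, with this $M$ and with $\rho$ in place of $\varepsilon$. Choose $c_1,c_2=O(\rho)$ so that $f^\inn=b+\psi$ has the mass and the energy of $\ff$. For small $\rho$ we have $f^\inn>0$ on $\T\setminus\{0\}$, and $g^\inn=f^\inn/\ff-1$ satisfies
\[
 \|\omega^{-1/2}g^\inn\|_{L^q}\le C\rho^{1/q-1/2}\le\varepsilon .
\]
This proves (i).

For (ii), suppose that $F$ is such a mild solution, and let $f$ be the homogeneous solution from (i). The operator $\mathcal C$ is locally Lipschitz on $\omega^{-1}L^\infty$ \cite[Theorem 1]{GLM}, and $|v|\le1/2$. Therefore, on compact subintervals of $[0,T)$, the function
\[
 d(t)=\operatorname*{ess\,sup}_{|x|\le1-t/2,\ p\in\T}\omega\,|F(t,x,p)-f(t,p)|
\]
satisfies $d(t)\le C\int_0^td$. So $F=f$ for $|x|\le1-t/2$ and $t<T$. This contradicts Theorem \ref{thm:blowup}(i).
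\end{proof}

\appendix

\section{Some properties of the collision operator}

\subsection{Proof of Lemma \ref{lem:manifold}}\label{app:manifold}

\underline{Item (i).} In the variables $s,\xi,\eta$, the second equation in \eqref{eq:surface2} reads $\cosh2s-\cosh(\xi-\eta)=1+\cosh(\xi+\eta)$. This is the last equation in \eqref{eq:surface}. On that surface,
\[
 \omega_0+\omega_1=\frac{2\cosh s\cosh\xi}{\cosh^2\xi+\sinh^2s}=\frac{2\cosh s}{\cosh\xi+\cosh\eta}=\omega_2+\omega_3,
\]
and
\[
 \tan\frac{p_0+p_1}4\,\tan\frac{p_2+p_3}4=-\frac{\cosh\xi}{\sinh s}\cdot\frac{\cosh\eta}{\sinh s}=-1 .
\]
The last identity gives $p_0+p_1-p_2-p_3=\pm2\pi$, so the quadruple is a nontrivial resonance. For $u_0\ne u_2$, \eqref{eq:surface2} has exactly one solution $(u_1,u_3)$. It must therefore be the nontrivial solution of \cite{LS08}.

\underline{Item (ii).} Put $y=\sinh\frac{u_0-u_2}2$ and $z=\cosh^2\frac{u_0+u_2}2\ge1$. From \eqref{eq:surface2},
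\[
 \frac1{\omega_0\omega_2}=z+y^2,\qquad \frac1{\omega_1\omega_3}=z+\frac{z^2}{y^2},\qquad
 |\sinh(u_1-u_3)|=\frac{2z\sqrt{z^2+y^2}}{y^2}.
\]
Also $F_+=\omega_0^2\omega_2^2\big(\sinh^2(u_0+u_2)+4z+4y^2\big)=4\omega_0^2\omega_2^2(z^2+y^2)$. Hence
\begin{equation}\label{eq:sigma}
 \sigma_{02}=\frac{\omega_1\omega_3}{2\sqrt{z^2+y^2}}=\frac{\omega_0\omega_2\,y^2}{2z\sqrt{z^2+y^2}}
 =\frac{\omega_0\omega_2}{|\sinh(u_1-u_3)|}=\frac{\omega_0\omega_1\omega_2\omega_3}{2|v_1-v_3|},
\end{equation}
where $v_j=v(p_j)$ and we used $2|v_i-v_j|=\omega_i\omega_j|\sinh(u_i-u_j)|$. The bounds on $\sigma_{02}$ follow, since $y^2\le(\omega_0\omega_2)^{-1}$.

Differentiating the resonance conditions at fixed $p_0$ gives
\[
 \frac{|dp_2|}{|v_1-v_3|}=\frac{|dp_3|}{|v_1-v_2|}=\frac{|dp_1|}{|v_2-v_3|}.
\]
This proves \eqref{eq:density} and the invariance of $\nu_{p_0}$ under $2\leftrightarrow3$. The invariance of $\nu$ under $(0,1)\leftrightarrow(2,3)$ is the symmetry of $\sigma_{02}$ in $p_0,p_2$. Together these give the invariance under $0\leftrightarrow1$. For given $u_0$ and $u_1$, \eqref{eq:surface} determines $\eta$ up to sign.

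\underline{Item (iii).} With $s=\frac{u+u'}2$ and $\xi=\frac{u-u'}2$, the two partial derivatives of $\log\Psi$ are $\coth s\mp\frac12\tanh\xi$. They have the sign of $s$ and modulus at least $1/2$. On each of the half-lines $s>0$ and $s<0$, the function $u'\mapsto\log\Psi$ is therefore a monotone bijection onto $\mathbb R$. So $\cF(u)$ has two points, and
\[
 \log\Psi(u,u')\ge\tfrac12\dist(u',\cF(u))\qquad\text{when }\Psi(u,u')\ge1 .
\]
Since $\Psi$ is symmetric, this gives \eqref{eq:fold}. Where $\Psi=1$ we have $|\coth s|\le\sqrt2$, so both derivatives have modulus in $[\frac12,2]$. The implicit function theorem gives the Lipschitz bound. \qed

\subsection{Weighted estimates for the kernel}

\begin{lemma}\label{lem:kernel}
For $j=1,2,3$, and for functions $g$ and $0\le h\le1$,
\begin{align}
 \sigma_{02}&\le C\omega_0^{5/3}\omega_2^{-1},\label{eq:K1}\\
 \int\omega_j^{-1}\,d\nu_{p_0}&\le C\omega_0,\label{eq:K2}\\
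 \int h(p_1)\,d\nu_{p_0}&\le C\omega_0^{5/3}\|\omega^{-1/2}h\|_{L^2}^{2/3},\label{eq:K3}\\
 \int\omega_0^{-1}g_1^2g_3^2\,d\nu&\le\tfrac12\|g\|_{L^2}^4 .\label{eq:K4}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{eq:sigma} we have $z\ge c\,\omega_2/\omega_0$ and $\sqrt{z^2+y^2}\ge z^\vartheta|y|^{1-\vartheta}$ for $0\le\vartheta\le1$. Hence
\[
 \sigma_{02}\le C(\omega_0\omega_2)^{(1-\vartheta)/2}(\omega_0/\omega_2)^{1+\vartheta}.
\]
The choice $\vartheta=1/3$ gives \eqref{eq:K1}. For \eqref{eq:K2} with $j=2,3$, use $\vartheta=0$ where $\omega_2\ge\omega_0$, and $\sigma_{02}\le(\omega_0\omega_2)^{1/2}$ elsewhere. For $j=1$, put $d=\dist(u_1,\cF(u_0))$. By \eqref{eq:density} and \eqref{eq:fold}, the integral is at most $C\omega_0\int\omega_1d^{-1/2}\,du_1\le C\omega_0$.

For \eqref{eq:K3}, we first show that $|u_0|\le3|u_1|+2|\eta|+C$. By reflection we may assume $s>0$. If $\xi\le0$, then $|u_0|\le|u_1|$. If $\xi>0$, then $u_0=4s-2\xi-3u_1$, and \eqref{eq:surface} gives $2s\le\xi+|\eta|+C$. This proves the inequality, and so $\omega_1^2\le C\omega_0^{2/3}\cosh^{4/3}\eta$. Since $\cosh\eta\ge e^{d/2}$, the image of $\nu_{p_0}$ in the variable $u_1$ has density at most
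\[
 C\omega_0^{5/3}\,\frac{\cosh^{1/3}\eta}{|\sinh\eta|}\le C\omega_0^{5/3}\,\frac{e^{d/6}}{\sqrt{e^d-1}} .
\]
The last fraction is bounded in $L^{3/2}(du_1)$, uniformly in $u_0$. Now apply H\"older's inequality, with
\[
 \|h\|_{L^3(du)}^3\le\|h\|_{L^2(du)}^2=\tfrac12\|\omega^{-1/2}h\|_{L^2}^2 .
\]

Finally, by Lemma \ref{lem:manifold}(ii), the density of $\nu$ in the variables $(p_1,p_3)$ is at most $\frac12\omega_0\omega_2$. This gives \eqref{eq:K4}.
\end{proof}

\subsection{Local solutions and the continuation criterion}\label{app:local}
The measures $\nu_{p_0}$ have uniformly bounded mass, so \eqref{eq:hom} is an ordinary differential equation on bounded functions, with a locally Lipschitz right-hand side. Its solution continues as long as it stays bounded. To see that it stays nonnegative, solve \eqref{eq:rates} with $|G|$ in place of $G$ and use uniqueness. The conservation laws follow from the symmetries of $\nu$.

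We now prove \eqref{eq:criterion}. By the symmetry $2\leftrightarrow3$ and the bound $\sigma_{02}\le\frac12$,
\[
 \Lambda\le\int f_2^2\,d\nu_{p_0}\le\tfrac12\|f\|_{L^2}^2,\qquad G\le\|f\|_{L^\infty}\Lambda .
\]
Dropping the loss term gives $\partial_tf\le\|f\|_{L^2}^2\|f\|_{L^\infty}$. So if $T<\infty$, then $\|f(t)\|_{L^2}$ is unbounded on $[0,T)$. By the symmetry $0\leftrightarrow1$,
\[
 \int fG\,dp=\int f_0f_1f_2f_3\,d\nu\le\int f^2\Lambda\,dp .
\]
Therefore $\frac d{dt}\|f\|_{L^2}^2\le2\|f\|_{L^2}^4$, that is, $\frac d{dt}\|f\|_{L^2}^{-2}\ge-2$. Integrating from $t$ to times close to $T$ at which $\|f\|_{L^2}$ is large gives \eqref{eq:criterion}.

\end{document}
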